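\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{keylemma}[equation]{Key Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notn}[equation]{Notation}
\newtheorem{subsec}[equation]{}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newenvironment{mysubsection}[1]{\begin{subsec}\textbf{#1.}}{\end{subsec}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1:}\ }
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
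\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Si}{\Sigma^{\infty}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\map}{\operatorname{map}}

\begin{document}

\title{The asymptotic structure of unstable homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bX$ be a simply-connected finite complex of dimension at most $2p-3$. For each $r$ we
compute the number of $\ZZ/p^r$ summands of $\pi_n\bX$ from the homology of $\Omega\bX$ and
the stable stems, with an error that grows like the $p$-th root of the size of
$H_n(\Omega\bX;\Fp)$. This is an asymptotic form of Hilton's theorem for arbitrary finite
complexes. It implies the conjecture of Huang and Theriault on rationally hyperbolic
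complexes at all but finitely many primes.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

In \cite{Hi}, Hilton wrote the homotopy groups of a wedge of spheres as a sum of homotopy
groups of spheres, indexed by a basis of a free Lie algebra. For a general simply-connected
space, Basu, Blanc and Sen \cite{BBS} proved an unstable form of a theorem of Joel Cohen:
the homotopy groups are generated, under primary and higher order operations, by the
\emph{atomic} classes, those with non-zero Hurewicz image over some prime field. This raises
two questions. Which classes are atomic, and what groups do they generate?

We answer both questions asymptotically, with finite coefficients, for the loop space of any
simply-connected finite complex $\bX$, at every prime which is not small compared with
$\dim\bX$. Hilton's theorem turns out to remain true up to a small error, once the free Lie
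algebra is replaced by the primitives in the homology of $\Omega\bX$. The error is measured
as follows:

\begin{defn}\label{dneg}
Let $\omega=\omega_p(\bX)$ be the larger of $1$ and
$\limsup_n(\dim H_n(\Omega\bX;\Fp))^{1/n}$. A sequence $f(n)$ is \emph{negligible} if
$$
|f(n)|~\leq~\omega^{n/p}\,e^{o(n)}~.
$$
We write $f(n)\approx g(n)$ if $f-g$ is negligible. A sequence of homomorphisms is an
\emph{asymptotic isomorphism} if their kernels and cokernels need only a negligible number
of generators.
\end{defn}

If $\bX$ has $\nu\geq1$ cells of positive dimension, and none of dimension one, then
$\omega_p(\bX)\leq\nu$ for every $p$, by \cite{AH}. Our results are of interest when
$\omega>1$.

\begin{thma}
Let $\bX$ be a simply-connected finite complex and $p$ an odd prime with $\dim\bX\leq 2p-3$.
\begin{enumerate}
\item[(a)] For each $r\geq1$ there are finite wedges $M_n$ of Moore spectra, and maps
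$\Si\Omega\bX\wedge\Sp/p^r\to M_n$, such that the induced homomorphisms
$\pi_n(\Omega\bX;\ZZ/p^r)\to\pi_nM_n$ form an asymptotic isomorphism.
\item[(b)] The Hurewicz map from $\pi_n(\Omega\bX;\ZZ/p)$ to the primitives of
$H_n(\Omega\bX;\Fp)$ has negligible cokernel.
\end{enumerate}
\end{thma}
\noindent See Theorem \ref{tmoore} below. Thus almost every primitive is the image of an
atomic class, and asymptotically the only higher structure is that of the Moore spectra.
This makes it possible to count summands.

\begin{defn}\label{dnumbers}
Write $z_r(G)$ for the number of $\ZZ/p^r$ summands in a finitely generated abelian group or
$\ZZ_p$-module $G$. Let $(E^r,\beta^r)$ be the mod $p$ homology Bockstein spectral sequence
of $\Omega\bX$, which consists of Hopf algebras \cite{Br1}, and let $PE^r$ denote the
primitives. Set
$$
\ell^r_j:=\dim PE^r_j\qquad\text{and}\qquad
a^r_j:=\rank\big(\beta^r:PE^r_{j+1}\to PE^r_j\big)~.
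$$
Finally, let $\sigma^r_k:=z_r(\pi_k(\Sp/p^r))$, and let $\pi^S_k$ be the $k$-th stable stem.
\end{defn}

\begin{thmb}
With $\bX$ and $p$ as in Theorem A, for every $r\geq1$ we have
$$
z_r(\pi_{n+1}\bX)~\approx~\sum_{j=1}^{n}
\Big(\ell^{r+1}_j\,z_r(\pi^S_{n-j})~+~a^r_j\,\sigma^r_{n-j}\Big)~.
$$
Up to a negligible error, the right hand side depends on $\bX$ only through the groups
$H_j(\Omega\bX;\ZZ_{(p)})$.
\end{thmb}
\noindent See Theorem \ref{tcount} and Proposition \ref{padditive} below.

Recall that $\bX$ is \emph{rationally hyperbolic} if $\pi_*\bX\otimes\QQ$ is infinite
dimensional. In that case $\rho:=\limsup_n(\rank\pi_n\bX)^{1/n}$ exceeds $1$. Following Huang
and Wu \cite{HW}, we call $\bX$ \emph{$\ZZ/p^r$-hyperbolic} if
$\liminf_n\frac1n\log\sum_{i\leq n}z_r(\pi_i\bX)>0$. Huang and Theriault conjectured that a
rationally hyperbolic finite complex is $\ZZ/p^r$-hyperbolic for all $p$ and $r$
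\cite[Conjecture 1.6]{HT}. This is a quantitative strengthening of the hyperbolic direction
of Moore's conjecture on exponents.

\begin{thmc}
A rationally hyperbolic simply-connected finite complex $\bX$ is $\ZZ/p^r$-hyperbolic for
all $r\geq1$, at all but finitely many primes $p$. It suffices that $\dim\bX\leq2p-3$ and
$\omega_p(\bX)<\rho^{\,p}$. For such $p$, the number of $\ZZ/p^r$ summands grows at least at
the exponential rate $\rho$ of the rational homotopy groups.
\end{thmc}
\noindent See Theorem \ref{thyper} below. We do not settle the conjecture at the remaining
primes.

\begin{remark}\label{rearlier}
Earlier results concern special classes of spaces. Huang and Wu treated Moore spaces
\cite{HW}, and Boyde treated wedges of spheres and spaces satisfying certain homological
conditions \cite{Bo1,Bo2}. At almost all primes, the conjecture is known for various inert
cell attachments and skeleta of Poincar\'e duality complexes \cite{HT,Hu1,BCHST}; see
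\cite{Hu2,El} for other recent cases. These arguments rely largely on splitting loop spaces.
Splittings at large primes were found by McGibbon and Wilkerson for elliptic complexes
\cite{MW}, and by Anick for two-cones \cite{An}. We neither use nor prove any product
decomposition of $\Omega\bX$.

Instead, we pass to a cover of $\Omega\bX$ whose connectivity is about $n/p$. Through degree
$n$ this cover is the infinite loop space of a spectrum $\Lambda$. We show that $\Lambda$
maps almost injectively to $\Si\Omega\bX$ on each page of the Bockstein spectral sequence,
and that the target is a wedge of Moore spectra.

Several ingredients have classical sources. Our use of the Eilenberg--Moore spectral sequence
follows Moore and Smith \cite{MS}; it was applied to connected covers in \cite{CCS}. That
$p$-th powers control the homology of a differential Hopf algebra goes back to Browder
\cite{Br2}; see also \cite{CMN,Ha,Sc}.\end{remark}

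\begin{notn}\label{snac}
Throughout, $p$ is an odd prime, and (co)homology has coefficients in $\Fp$ unless otherwise
indicated. We write $\Sp$ for the $p$-local sphere spectrum and $E/p^r$ for
$E\wedge\Sp/p^r$. The identity of $\Sp/p^r$ has order $p^r$, since $p$ is odd. The term
\emph{Moore spectrum} refers to $\Sigma^j\Sp/p^s$.

A \emph{Hopf algebra} is from now on connected, graded commutative, coassociative and of
finite type over $\Fp$. Its indecomposables are denoted by $Q$. We write $h_B(t)$ for the
Poincar\'e series of $B$, and $\gen(G):=\dim G\otimes\Fp$. The cohomology Bockstein spectral
sequence is denoted by $(E_s(-),\beta_s)$, so that $\ell^s_j=\dim Q^jE_s(\Omega\bX)$.

We use the fact that $\gen(\pi^S_k)\leq e^{o(k)}$ (see \cite{Bu}). It follows that
$\sigma^r_k\leq e^{o(k)}$.
\end{notn}

\section{Indecomposables in Hopf algebras}\label{chopf}

A highly connected Hopf algebra behaves as in characteristic zero, through $p$ times its
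connectivity. In this section we estimate how much the indecomposables change when we make a
Hopf algebra highly connected.

\begin{mysubsection}{Negligible modules}\label{snegl}
Fix $\omega\geq1$, and for each large $n$ let
\begin{equation}\label{eqm}
m~=~m(n)~:=~\lfloor n/p+\sqrt n\rfloor~.
\end{equation}
Then $\omega^m$ is negligible and $pm-n\to\infty$. A sequence $V(n)$ of non-negatively graded
modules over $\Fp$ or $\ZZ_p$ is called \emph{negligible} if, for each constant $c$, the
sequence $\sum_{j\leq n+c}\gen V(n)_j$ is negligible. Asymptotic isomorphisms of graded
modules are defined accordingly. They need only be defined in degrees below $pm-2$.

Negligible sequences of modules are closed under subquotients, extensions and shifts.
Asymptotic isomorphisms therefore have the two-out-of-three property, and an asymptotic
isomorphism of complexes induces one in cohomology.
\end{mysubsection}

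We begin with a form of the Hopf--Borel argument.

\begin{lemma}\label{lborel}
Let $B$ be a Hopf algebra and $N\subseteq B$ a graded subalgebra with
$\Delta(N)\subseteq B\otimes N$ (for example, $N=B$).
\begin{enumerate}
\item[(a)] If $N$ vanishes in degrees $0<i<k$, it is free graded commutative in degrees
$<pk$.
\item[(b)] For $0<t<1$ and $j\geq1$ we have $\dim Q^jN\leq 2t^{-j}\log h_B(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_1,x_2,\dotsc$ be a minimal set of homogeneous generators of $N$, ordered by degree.
We claim that the monomials in which even generators have exponent $<p$, and odd generators
have exponent $\leq1$, are linearly independent.

Otherwise, choose a relation $f=0$ among them of least degree, and let $x_l$ be the last
generator occurring in $f$. Let $\pi:N\to\Fp[\epsilon]/(\epsilon^2)$ be the algebra map that
sends $x_l$ to $\epsilon$ and the other generators to $0$. For degree reasons,
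$(1\otimes\pi)\Delta$ sends $x_i$ to $x_i\otimes1$ for $i<l$, and sends $x_l$ to
$x_l\otimes1+1\otimes\epsilon$. Applying it to $f$ gives $\partial f/\partial x_l=0$. As the
exponents are $<p$, this is a non-trivial relation of lower degree, a contradiction.

This proves (a). It also shows that $\prod_i(1+t^{|x_i|})\leq h_B(t)$, and (b) follows since
$\log(1+x)\geq x/2$ on $[0,1]$.
\end{proof}

\begin{keylemma}\label{lkey}
Let $m\geq2$, and let $g:B\to H$ be a map of Hopf algebras which is bijective in degrees
$<m$ and injective in degree $m$. Suppose we have a convergent multiplicative spectral
sequence of Eilenberg--Moore type
$$
\Tor_B(H,\Fp)~\Longrightarrow~F~,
$$
with $F$ a connected graded commutative algebra. Then for $j<pm$ and $0<t<1$, the kernel and
cokernel of the map $Q^jH\to Q^jF$ induced by the edge homomorphism have dimension at most
$2t^{-j-1}\log h_B(t)$.
\end{keylemma}

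Here the total degree is internal degree minus homological degree. The differentials raise
the total degree by one, and lower the homological degree by at least two.

\begin{proof}
Let $B'$ be the image of $g$, let $\overline H:=H\otimes_{B'}\Fp$, and let
$$
N~:=~\{b\in B\mid(1\otimes g)\Delta b=b\otimes1\}~.
$$
Then $N$ is a subalgebra with $\Delta(N)\subseteq B\otimes N$. Its augmentation ideal lies in
the kernel of $g$, so it vanishes in degrees $\leq m$. The Hopf algebra $\overline H$
vanishes in degrees $0<i<m$.

By \cite[Theorems 4.4 and 4.7]{MM}, $H$ is free over $B'$, and $B$ is free over $N$ with
$B\otimes_N\Fp\cong B'$. Change of rings therefore gives an isomorphism of algebras
$$
\Tor_B(H,\Fp)~\cong~\overline H\otimes\Tor_N(\Fp,\Fp)~.
$$
By Lemma \ref{lborel}(a), $N$ is free graded commutative in degrees $<p(m+1)$. Comparing bar
complexes, $\Tor_N(\Fp,\Fp)$ thus agrees in total degrees $<pm$ with the exterior and divided
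power algebra on $\sigma QN=\Tor_{N,1}(\Fp,\Fp)$. As $\sigma QN$ lies in total degrees
$\geq m$, only divided powers of order $<p$ occur in this range. Lemma \ref{lborel}(a) also
applies to $\overline H$. Hence, in total degrees $<pm$, the $E_2$-term is the free graded
commutative algebra on $Q\overline H\oplus\sigma QN$.

These generators have homological degree $0$ or $1$, so they are permanent cycles. It follows
that no differential leaves or enters a total degree $<pm$. In that range $F$ is generated by
lifts of these generators, and has the same dimensions as the free algebra on them, so it is
that free algebra. Thus
$$
Q^jF~\cong~Q^j\overline H\oplus Q^{j+1}N\qquad(j<pm)~.
$$
The edge homomorphism induces the surjection $Q^jH\to Q^j\overline H$, whose kernel is the
image of $Q^jB$. Now apply Lemma \ref{lborel}(b) to $B$ and to $N$.
\end{proof}

\begin{mysubsection}{Power maps}\label{spower}
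Fix a positive integer $\lambda$ which is a primitive root mod $p$. For a Hopf algebra $C$
with augmentation ideal $I$, let $\psi$ be the $\lambda$-th convolution power of the
identity. This is an algebra map, acting on $I^k/I^{k+1}$ by $\lambda^k$. Let $C_\lambda$ be
its generalized eigenspace for the eigenvalue $\lambda$.

Suppose that $C$ vanishes in degrees $0<i<m$. In degrees $<pm$ we then have $I^p=0$, while
$\lambda^k\not\equiv\lambda\pmod p$ for $2\leq k<p$. Hence in these degrees $I^2$ is the sum
of the other generalized eigenspaces of $\psi$ on $I$, and
\begin{equation}\label{eqeigen}
C_\lambda~\xrightarrow{\ \cong\ }~QC\qquad\text{in degrees }<pm~.
\end{equation}
\end{mysubsection}

\begin{prop}\label{pdha}
Let $(C,\delta)$ be a differential Hopf algebra, with $\delta$ of degree $+1$ and
$\dim C^j\leq\omega^je^{o(j)}$. Then the natural map $QH(C)\to H(QC)$ is an asymptotic
isomorphism.
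\end{prop}

\begin{proof}
Let $m=m(n)$, and let $D\subseteq C$ be the subalgebra generated by $C^{<m}$ and
$\delta C^{m-1}$. It is a differential Hopf subalgebra. The quotient
$\overline C:=C\otimes_D\Fp$ is a differential Hopf algebra vanishing in degrees $0<i<m$. By
naturality and the two-out-of-three property, it suffices to show that the three maps
$$
QH(C)\to QH(\overline C)~,\qquad QH(\overline C)\to H(Q\overline C)~,\qquad
H(QC)\to H(Q\overline C)
$$
are asymptotic isomorphisms.

\step{1}
By \cite[Theorem 4.4]{MM}, $C\cong D\otimes\overline C$ as a graded $D$-module and
$\overline C$-comodule. Let $T_k\subseteq\overline C$ consist of the elements of degree $<k$
and the cycles of degree $k$. This is a differential subcoalgebra, and the coaction on
$T_k/T_{k-1}$ is trivial because $\overline C^1=0$. The cotensor products
$C\,\square_{\overline C}\,T_k$ thus filter $C$ by differential $D$-modules with quotients
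$D\otimes(T_k/T_{k-1})$.

It follows that the bar construction $B(C,D,\Fp)$, with its shuffle product, maps to
$\overline C$ by a multiplicative quasi-isomorphism. Filtering by length gives a convergent
multiplicative spectral sequence
$$
\Tor_{H(D)}(H(C),\Fp)~\Longrightarrow~H(\overline C)~.
$$
The map $H(D)\to H(C)$ is bijective in degrees $<m$ and injective in degree $m$, and
$$
\log h_{H(D)}(t)~\leq~\log h_D(t)~\leq~\frac1{1-t}\sum_{i=1}^m\dim C^i~.
$$
The last sum is negligible. Since $t$ may be taken arbitrarily close to $1$, Key Lemma
\ref{lkey} shows that the first map is an asymptotic isomorphism.

\step{2}
The map $\psi$ on $\overline C$ commutes with $\delta$ and induces the corresponding map on
$H(\overline C)$, so $H(\overline C_\lambda)=H(\overline C)_\lambda$. By \eqref{eqeigen},
applied to $\overline C$ and to $H(\overline C)$, the second map is bijective in degrees
$<pm-1$.

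\step{3}
The map $QC\to Q\overline C$ is onto, and its kernel lies in degrees $\leq m$, so is
negligible. The third map is therefore an asymptotic isomorphism.
\end{proof}

\section{Connected covers of loop spaces}\label{ccover}

In this section $\bX$ is any simply-connected space of finite type with
$\omega=\omega_p(\bX)<\infty$, and $\bY:=\Omega\bX$. For $m\geq2$ we have a fibration
sequence of loop spaces
\begin{equation}\label{eqfib}
\bY'~\longrightarrow~\bY~\longrightarrow~\bY''~,
\end{equation}
where $\bY'$ is the $(m-1)$-connected cover and $\bY''$ is the $(m-1)$-st Postnikov section.
At first $m$ is arbitrary. Set $R(k):=\sum_{i\leq k}\gen(\pi_i\bY)$.

\begin{lemma}\label{lcover}
For each $0<t<1$ there is a constant $\kappa(t)$, independent of $m$, such that for $j<pm$
the kernel and cokernel of $Q^jH^*\bY\to Q^jH^*\bY'$ have dimension at most
$\kappa(t)\,t^{-j}R(m-1)$.
\end{lemma}

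\begin{proof}
The fibration \eqref{eqfib} is principal with connected group, so $\pi_1\bY''$ acts trivially
on $H^*\bY'$. Its Eilenberg--Moore spectral sequence therefore converges \cite{Dw}, and Key
Lemma \ref{lkey} applies with $B=H^*\bY''$, $H=H^*\bY$ and $F=H^*\bY'$.

It remains to bound $\log h_B(t)$. Let $\mathcal A$ be the Steenrod algebra. The series
$h_{\mathcal A}(t)$ converges for $0<t<1$. For $G$ cyclic and $i\geq1$, the algebra
$H^*K(G,i)$ is free graded commutative on classes of degree $i+|I|$, indexed by a set of
admissible monomials $I$ (see \cite{Ca}). The logarithm of its Poincar\'e series is thus at
most $h_{\mathcal A}(t)/(1-t)$, and is $0$ if $G\otimes\Fp=0$. The Serre spectral sequences
of the Postnikov tower now give
$$
\log h_B(t)~\leq~R(m-1)\,h_{\mathcal A}(t)/(1-t)~.\qedhere
$$
\end{proof}

We next split off the linear part of $\Si\bY'$. The method of splitting by eigenvalues is
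classical; compare \cite{CS}.

\begin{prop}\label{plambda}
The $p$-completion of $\Si\bY'$ has an $(m-1)$-connected wedge summand $\Lambda$ with the
following properties:
\begin{enumerate}
\item[(a)] In degrees $<pm$, restriction induces an isomorphism $QH^*\bY'\cong H^*\Lambda$.
\item[(b)] The stabilization map carries $\pi_j\bY'$ and $\pi_j(\bY';\ZZ/p^r)$ into the
summand corresponding to $\Lambda$. For $j\leq pm-2$ it gives isomorphisms
$\pi_j\bY'\otimes\ZZ_p\cong\pi_j\Lambda$ and $\pi_j(\bY';\ZZ/p^r)\cong\pi_j(\Lambda/p^r)$.
\end{enumerate}
\end{prop}

\begin{proof}
The $\lambda$-th power map $\mu:\bY'\to\bY'$ induces $\psi$ on $H^*\bY'$. Consider the stable
self-map $\theta:=(\mu-\lambda)^{p-1}$. In cohomology, $\theta$ is nilpotent on the
generalized $\lambda$-eigenspace of $\psi$, and $1-\theta$ is nilpotent on the other
generalized eigenspaces. Hence $\Si\bY'$ maps by a mod $p$ homology equivalence to the wedge
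of the telescopes of $1-\theta$ and of $\theta$. Let $\Lambda$ be the $p$-completion of the
first. Then (a) follows from \S\ref{spower}.

On the homotopy groups of $\bY'$, with or without coefficients, $\mu$ is multiplication by
$\lambda$. Their stable images are thus killed by $\theta$, and vanish in the second
telescope. This is the first assertion of (b).

Let $f:\bY'\to\Omega^\infty\Lambda$ be adjoint to the projection. By (a) and Lemma
\ref{lborel}(a), in degrees $<pm$ the algebra $H^*\bY'$ is free graded commutative on
$H^*\Lambda$, and $f^*$ is onto. On the other hand, $\Si\Omega^\infty\Lambda$ has a convergent
Goodwillie tower with layers $(\Lambda^{\wedge k})_{h\Sigma_k}$ (see \cite{AK}). For $k<p$ the
$k$-th layer has cohomology the $k$-th graded symmetric power of $H^*\Lambda$, and for
$k\geq p$ it is $(pm-1)$-connected. So $\dim H^j\Omega^\infty\Lambda\leq\dim H^j\bY'$ for
$j<pm$, and $f^*$ is bijective in those degrees. The rest of (b) follows from the mod $p$
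Whitehead theorem.
\end{proof}

For any connective $p$-complete spectrum $E$ of finite type, a minimal cell structure gives
\begin{equation}\label{eqcells}
\gen(\pi_nE)~\leq~\sum_{j\leq n}\dim H_jE\cdot\gen(\pi^S_{n-j})~.
\end{equation}
From this we recover a bound due to Henn and Iriye \cite{He,Ir} (see also \cite{Bu}):

\begin{lemma}\label{lgrowth}
We have $R(n)\leq\omega^ne^{o(n)}$.
\end{lemma}

\begin{proof}
Fix $\eta>1$. For large $n$ take $m=\lceil(n+2)/p\rceil$, so that $m\leq n\leq pm-2$ and
$m-1\leq n/2$. By Proposition \ref{plambda} and Lemma \ref{lcover} with $t=1/\eta$, we have
$\gen(\pi_n\bY)=\gen(\pi_n\Lambda)$ and
$$
\dim H_j\Lambda~\leq~\dim H_j\bY+\kappa(t)\,\eta^jR(\lfloor n/2\rfloor)\qquad(j\leq n)~.
$$
By \eqref{eqcells} there is therefore a constant $K$ such that
$$
R(n)~\leq~K\eta^{2n}\big(\omega^n+R(\lfloor n/2\rfloor)\big)
$$
for all $n$. Induction on $n$ now gives $R(n)\leq K'(\omega\eta^5)^n$ for a suitable constant
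$K'$.
\end{proof}

From now on $m=m(n)$ is given by \eqref{eqm}, so that $\bY'$ and $\Lambda$ depend on $n$. Let
$u$ be the composite of $\Lambda\to(\Si\bY')^\wedge_p\to(\Si\bY)^\wedge_p$.

\begin{prop}\label{pbock}
For each fixed $s\geq1$, the map $u$ induces an asymptotic isomorphism
$\varphi_s:QE_s(\bY)\to E_s(\Lambda)$.
\end{prop}

\begin{proof}
By Proposition \ref{plambda}(a), $u^*$ kills products in degrees $<pm$. The same is then true
on each page, so $\varphi_s$ is defined in these degrees, and it commutes with $\beta_s$.

By Lemma \ref{lgrowth}, $R(m-1)$ is negligible. Lemma \ref{lcover}, with $t$ arbitrarily
close to $1$, thus gives the case $s=1$. In degrees $<pm-1$, the map $\varphi_{s+1}$ is the
composite
$$
QH(E_s(\bY))~\longrightarrow~H(QE_s(\bY))~\xrightarrow{H(\varphi_s)}~H(E_s(\Lambda))~.
$$
The first map is an asymptotic isomorphism by Proposition \ref{pdha}, and the second by
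induction.
\end{proof}

\begin{corollary}\label{cprim}
For each $s\geq1$:
\begin{enumerate}
\item[(a)] $\ell^s_n-\ell^{s+1}_n\approx a^s_n+a^s_{n-1}$.
\item[(b)] $\ell^s_n\geq\rank\pi_n\bY-f(n)$ for some negligible sequence $f$.
\end{enumerate}
\end{corollary}

\begin{proof}
The complex $QE_s(\bY)$ is dual to $PE^s$, so its $n$-th cohomology has dimension
$\ell^s_n-a^s_n-a^s_{n-1}$. Part (a) thus follows from Proposition \ref{pdha}. For (b), note
that $\dim E^n_s(\Lambda)$ is at least the $\ZZ_p$-rank of the $n$-th $p$-adic homology group
of $\Lambda$. This is the $\ZZ_p$-rank of $\pi_n\Lambda$, which equals $\rank\pi_n\bY$ for
large $n$. Now apply Proposition \ref{pbock}.
\end{proof}

\section{The stable type of a loop space}\label{cstable}

We now bring in the dimension of $\bX$. Although $\Omega\bX$ has infinitely many cells, its
action on its own chains is classified by a map out of $\bX$, and we can lift this map by
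obstruction theory on the cells of $\bX$.

\begin{prop}\label{psplit}
If $\bX$ is a simply-connected finite complex of dimension at most $2p-3$, then
$\Si\Omega\bX$ is $p$-locally a wedge of spheres and Moore spectra.
\end{prop}

\begin{proof}
We work $p$-locally, and write $H\ZZ$ for $H\ZZ_{(p)}$. For $j\geq0$ let $L_j$ be a wedge of
spheres and Moore spectra with integral homology $H_j(\Omega\bX;\ZZ_{(p)})$, concentrated in
degree $j$. It is $(j-1)$-connected, of dimension at most $j+1$, and $L_0=\Sp$. Set
$L^{\geq j}:=\bigvee_{i\geq j}L_i$ and $L:=L^{\geq0}$. Choose an equivalence of
$H\ZZ$-modules
\begin{equation}\label{eqident}
H\ZZ\wedge L~\simeq~H\ZZ\wedge\Omega\bX_+
\end{equation}
which takes the unit $1\in\pi_0L_0$ to the class of the constant loop. The spectra
$L^{\geq j}$ form a filtered spectrum $L^\bullet$, and $H\ZZ\wedge L^\bullet$ is the
Whitehead tower of $H\ZZ\wedge L$.

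\step{1}
The chains on the fibers of the path fibration form a local system of $H\ZZ$-modules on
$\bX$, with fiber \eqref{eqident}. The Whitehead tower is functorial, so we obtain a local
system of filtered $H\ZZ$-modules. Since $\bX$ is simply-connected, it is classified by a
pointed map
$$
\chi:\bX\longrightarrow B\Aut_1(H\ZZ\wedge L^\bullet)~,
$$
where $\Aut_1$ is the identity component of the space of filtered automorphisms.

\step{2}
The filtered spectrum $L^\bullet$ is the sum of the free filtered spectra on $L_j$ in
filtration $j$. On filtered endomorphism spectra, base change to $H\ZZ$ is therefore the map
$$
\prod_j\map(L_j,L^{\geq j})~\longrightarrow~\prod_j\map(L_j,H\ZZ\wedge L^{\geq j})~.
$$
Its fiber is $\prod_j\map(L_j,\tau_{\geq1}\Sp\wedge L^{\geq j})$. The homotopy groups of
$\tau_{\geq1}\Sp$ start in degree $2p-3$, and $\dim L_j\leq j+1$, so the homotopy groups of
the fiber vanish below degree $2p-4$. Hence
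$$
B\Aut_1(L^\bullet)~\longrightarrow~B\Aut_1(H\ZZ\wedge L^\bullet)
$$
is $(2p-3)$-connected, and $\chi$ has a pointed lift to $B\Aut_1(L^\bullet)$.

\step{3}
Looping the lift and forgetting the filtration gives a map $\Omega\bX\to\Aut(L)$. Evaluation
at $1\in\pi_0L$ then gives a map $\Si\Omega\bX_+\to L$. After smashing with $H\ZZ$, it is the
map obtained by letting $\Omega\bX$ act by translation on the constant loop in
$H\ZZ\wedge\Omega\bX_+$. This is an equivalence. Since both spectra are connective,
$\Si\Omega\bX_+\simeq L$, and so $\Si\Omega\bX\simeq L^{\geq1}$.
\end{proof}

\begin{remark}\label{rsplit}
The dimension hypothesis is used only through Proposition \ref{psplit}. Theorems A and B thus
hold for every simply-connected $\bX$ of finite type with $\omega_p(\bX)<\infty$, at every odd
prime where $\Si\Omega\bX$ splits in this way.
\end{remark}

\section{Counting summands}\label{ccount}

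In this section $\bX$ is a simply-connected finite complex with $\dim\bX\leq2p-3$. We keep
the notation $\bY$, $\Lambda$ and $u$ of Section \ref{ccover}.

\begin{thm}\label{tmoore}
Fix $r\geq1$. For all large $n$ there is a finite wedge $M_n$ of Moore spectra
$\Sigma^j\Sp/p^s$, with $s\leq r$, and a map $g_n:\Si\bY/p^r\to M_n$, such that:
\begin{enumerate}
\item[(a)] The composites $\pi_n(\bY;\ZZ/p^r)\to\pi_n(\Si\bY/p^r)\to\pi_nM_n$ form an
asymptotic isomorphism.
\item[(b)] If $M_n$ has $c_j(n)$ summands $\Sigma^j\Sp/p^r$, then
$\sum_{j\leq n}|c_j(n)-\ell^r_j|$ is negligible.
\end{enumerate}
Moreover, the Hurewicz map $\pi_n(\bY;\ZZ/p)\to PH_n\bY$ has negligible cokernel.
\end{thm}

\begin{proof}
Write $A:=\Si\bY/p^r$ and $W:=\Lambda/p^r$, and let $v:W\to A$ be induced by $u$.

\step{1}
Since $p$ is odd, the smash product of two Moore spectra is a wedge of two Moore spectra. So
$A$ is a wedge of Moore spectra, by Proposition \ref{psplit}. Consequently every class in
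$H^j(A;\ZZ/p^s)$ is the pullback of the fundamental class along a map $A\to\Sigma^j\Sp/p^s$.
Indeed, such a class is supported on summands of dimension at most $j+1$, while
$\Sigma^j\Sp/p^s\to\Sigma^jH\ZZ/p^s$ is $(j+2)$-connected.

\step{2}
There is a natural K\"unneth isomorphism $E_s(-/p^r)\cong E_s(-)\otimes E_s(\Sp/p^r)$. Thus
$E_s(W)=0$ for $s>r$, and by Proposition \ref{pbock} the map $v^*:E_s(A)\to E_s(W)$ has
negligible cokernel for each $s\leq r$.

Filter $H^*W$ by the Bockstein cycles and boundaries:
$$
0=B_0\subseteq B_1\subseteq\dotsb\subseteq B_r=Z_r\subseteq\dotsb\subseteq Z_1\subseteq
Z_0=H^*W~.
$$
Here $Z_{s-1}$ is the image of $H^*(W;\ZZ/p^s)$, we have $E_s(W)=Z_{s-1}/B_{s-1}$, and
$\beta_s$ induces an isomorphism $Z_{s-1}/Z_s\cong B_s/B_{s-1}$. For each $s\leq r$ and
$j<pm$, choose classes in $H^j(A;\ZZ/p^s)$ which map to a basis for the image of
$$
H^j(A;\ZZ/p^s)~\longrightarrow~(Z_{s-1}/Z_s)^j~.
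$$
These images have negligible codimension. By Step 1, each chosen class is realized by a map
$A\to\Sigma^j\Sp/p^s$. Let $g_n:A\to M_n$ be the resulting map to the wedge of the targets.

\step{3}
The cohomology of a summand $\Sigma^j\Sp/p^s$ has a basis $\iota,\beta_s\iota$. As we run over
the summands with a given $s$, the classes $\iota$ pull back under $g_nv$ to independent
elements of $Z_{s-1}/Z_s$, and the classes $\beta_s\iota$ to independent elements of
$B_s/B_{s-1}$. In both cases they span a subspace of negligible codimension. Therefore
$(g_nv)^*:H^*M_n\to H^*W$ is injective, with negligible cokernel.

The cofiber of $g_nv$ thus has negligible mod $p$ homology. By \eqref{eqcells} it has
negligible homotopy groups, so $\pi_nW\to\pi_nM_n$ is an asymptotic isomorphism. For large $n$
we have $m<n\leq pm-2$. Proposition \ref{plambda}(b) then identifies $\pi_n(\bY;\ZZ/p^r)$ with
$\pi_nW$, in such a way that $v$ induces the stabilization map. This proves (a).

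\step{4}
The complex $E_r(W)=E_r(\Lambda)\otimes E_r(\Sp/p^r)$ is the cone on the identity of
$E_r(\Lambda)$, up to a shift. Hence $(Z_{r-1}/Z_r)^j$ has the same dimension as
$E^j_r(\Lambda)$, and (b) follows from Step 2 and Proposition \ref{pbock}.

\step{5}
Let $r=1$. By Step 3, $g_nv$ induces asymptotic isomorphisms on both $\pi_n$ and
$H_n(-;\ZZ)$. The Hurewicz map of $M_n$ is onto, so that of $W$,
$$
\pi_nW~\longrightarrow~H_n(W;\ZZ)=H_n\Lambda~,
$$
has negligible cokernel. The mod $p$ Hurewicz map of $\bY$ is its composite with
$u_*:H_n\Lambda\to PH_n\bY$. The latter is dual to $\varphi_1$, so it is an asymptotic
isomorphism.
\end{proof}

\begin{mysubsection}{From finite coefficients to summands}\label{sbock}
For a space or spectrum $E$ of finite type, let $b^r_n(E)$ be the number of cyclic summands of
$\pi_nE\otimes\ZZ_p$ of order at least $p^r$ (including the infinite ones), plus the number of
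finite cyclic summands of $\pi_{n-1}E\otimes\ZZ_p$ of order at least $p^r$. Thus
\begin{equation}\label{eqbz}
b^r_n(E)-b^{r+1}_n(E)~=~z_r(\pi_nE)+z_r(\pi_{n-1}E)~.
\end{equation}
When $E$ is a spectrum, the exact sequence of $\ZZ/p^r$-modules
$$
0\to\pi_nE\otimes\ZZ/p^r\to\pi_n(E/p^r)\to\Tor(\pi_{n-1}E,\ZZ/p^r)\to0
$$
splits. Indeed, an element of order $p^s$ on the right lifts to $\pi_n(E/p^s)$, which is
killed by $p^s$. The map $\Sp/p^s\to\Sp/p^r$ of degree one on the top cell carries this to a
lift of order $p^s$ in $\pi_n(E/p^r)$. Consequently
\begin{equation}\label{eqbr}
b^r_n(E)~=~z_r(\pi_n(E/p^r))~=~\dim p^{r-1}\pi_n(E/p^r)~.
\end{equation}
In particular $b^r_k(\Sp)=\sigma^r_k$.
\end{mysubsection}

\begin{thm}\label{tcount}
For each $r\geq1$ we have
\begin{align}
b^r_n(\bY)~&\approx~\sum_{j=1}^n\ell^r_j\,\sigma^r_{n-j}~,\label{eqmainb}\\
z_r(\pi_{n+1}\bX)~&\approx~\sum_{j=1}^n
\Big(\ell^{r+1}_j\,z_r(\pi^S_{n-j})+a^r_j\,\sigma^r_{n-j}\Big)~.\label{eqmainz}
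\end{align}
\end{thm}

\begin{proof}
For large $n$ we have $b^r_n(\bY)=b^r_n(\Lambda)=\dim p^{r-1}\pi_n(\Lambda/p^r)$. The
asymptotic isomorphism $\pi_n(\Lambda/p^r)\to\pi_nM_n$ restricts to one between the subgroups
of $p^{r-1}$-th multiples. A summand $\Sigma^j\Sp/p^s$ of $M_n$ contributes nothing to
$p^{r-1}\pi_nM_n$ if $s<r$. If $s=r$, it contributes $\sigma^r_{n-j}$ to its dimension. Hence
$b^r_n(\bY)\approx\sum_jc_j(n)\,\sigma^r_{n-j}$. Since $\sigma^r_k\leq e^{o(k)}$, Theorem
\ref{tmoore}(b) gives \eqref{eqmainb}.

Now pass to generating series in $t$. Let $z$ and $\zeta$ be the series of $z_r(\pi_n\bY)$ and
$z_r(\pi^S_n)$, and let $\ell^r$, $a^r$ and $\sigma^r$ be those of the corresponding
sequences. Series with negligible coefficients are closed under multiplication by series with
coefficients bounded by $e^{o(n)}$. By \eqref{eqbz}, \eqref{eqmainb} and Corollary
\ref{cprim}(a),
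\begin{align*}
(1+t)z~\approx~\ell^r\sigma^r-\ell^{r+1}\sigma^{r+1}
~&=~\ell^{r+1}(\sigma^r-\sigma^{r+1})+(\ell^r-\ell^{r+1})\sigma^r\\
&\approx~(1+t)\big(\ell^{r+1}\zeta+a^r\sigma^r\big)~.
\end{align*}
Multiplying by $(1+t)^{-1}$ yields \eqref{eqmainz}.
\end{proof}

The formula can be evaluated without knowing the Hopf algebra structure. The Poincar\'e series
of $E^r$ is determined by the groups $H_j(\Omega\bX;\ZZ_{(p)})$. Define integers $e^r_j$ by
\begin{equation}\label{eqpbw}
h_{E^r}(t)~=~\prod_{j\text{ odd}}(1+t^j)^{e^r_j}\ \prod_{j\text{ even}}(1-t^j)^{-e^r_j}~.
\end{equation}

\begin{prop}\label{padditive}
We have $\ell^r_n\approx e^r_n$ and
$a^r_n\approx\sum_{j\leq n}(-1)^{n-j}(e^r_j-e^{r+1}_j)$. These values may be substituted in
Theorem \ref{tcount}.
\end{prop}

\begin{proof}
By Borel's theorem \cite[Theorem 7.11]{MM}, $E_r(\bY)$ is a tensor product of exterior
algebras on odd generators, and of algebras $\Fp[x]$ and $\Fp[x]/(x^{p^k})$ on even
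generators. It has $\ell^r_j$ generators in degree $j$. Each truncation multiplies the
Poincar\'e series by $1-t^{p^k|x|}$, where $k\geq1$. Hence
$$
0~\leq~\ell^r_n-e^r_n~\leq~\sum_{j\leq n/p}\ell^r_j~,
$$
and the last sum is negligible. The second formula follows from Corollary \ref{cprim}(a). The
substitution is allowed because $z_r(\pi^S_k)$ and $\sigma^r_k$ are bounded by $e^{o(k)}$.
\end{proof}

\section{Hyperbolic complexes}\label{chyper}

All terms on the right of \eqref{eqmainz} are non-negative, so any one of them gives a lower
bound. To use this we need two facts.

First, let $k_r:=2(p-1)p^{r-1}-1$. The image of $J$ is a direct summand of $\pi^S_{k_r}$, and
its $p$-component is cyclic of order $p^r$ (see \cite{Ad,Qu}). Thus
\begin{equation}\label{eqj}
z_r(\pi^S_{k_r})~\geq~1~.
\end{equation}
Second, let $\bX$ be a rationally hyperbolic simply-connected finite complex of dimension $d$.
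F\'elix, Halperin and Thomas \cite{FHT} proved that $1<\rho<\infty$ and
\begin{equation}\label{eqfht}
\sum_{i=n+1}^{n+d-1}\rank\pi_i\bX~=~\rho^{\,n}e^{o(n)}~.
\end{equation}

\begin{thm}\label{thyper}
Let $\bX$ be a rationally hyperbolic simply-connected finite complex of dimension $d$, and let
$p$ be a prime with $d\leq2p-3$ and $\omega_p(\bX)<\rho^{\,p}$. Then for every $r\geq1$,
$$
\sum_{i=n+1}^{n+d-1}z_r(\pi_i\bX)~\geq~\rho^{\,n}e^{-o(n)}~.
$$
In particular, $\bX$ is $\ZZ/p^r$-hyperbolic. The hypotheses hold for all but finitely many
primes $p$.
\end{thm}

\begin{proof}
By \eqref{eqmainz}, \eqref{eqj} and Corollary \ref{cprim}(b), there is a negligible sequence
$f$ with
$$
z_r(\pi_i\bX)~\geq~\rank\pi_{i-k_r}\bX-f(i)~.
$$
Sum over $d-1$ consecutive values of $i$ and apply \eqref{eqfht}. Since $\omega^{1/p}<\rho$,
the error is exponentially smaller than the main term.

For the last assertion, choose a finite cell structure for $\bX$, up to homotopy, with one
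vertex, no $1$-cells, and $\nu$ other cells. The Adams--Hilton model \cite{AH} is a tensor
algebra on $\nu$ generators of positive degree, so $\omega_p(\bX)\leq\nu$ for every $p$. The
hypotheses therefore hold as soon as $2p-3\geq d$ and $p>\log\nu/\log\rho$.
\end{proof}

This proves Theorem C. It includes the conjecture made in \cite{Hu1} for the complement of the
top cell in a rationally hyperbolic Poincar\'e duality complex, since that complement is again
rationally hyperbolic (as noted there).

Theorem B also determines the exact rate of growth, whenever this rate lies above the error
term:

\begin{corollary}\label{crate}
Let $\bX$ and $p$ be as in Theorem A, and set $\omega^{(r)}:=\limsup_n(\dim E^r_n)^{1/n}$. If
$\omega^{(r)}>\omega^{1/p}$, then
$$
\limsup_n\,z_r(\pi_n\bX)^{1/n}~=~\omega^{(r)}~.
$$
\end{corollary}

\begin{proof}
We have $\ell^r_n\leq\dim E^r_n$, while $h_{E^r}(t)$ is dominated by
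$\prod_j(1-t^j)^{-\ell^r_j}$. As $\omega^{(r)}>1$, it follows that
$\limsup_n(\ell^r_n)^{1/n}=\omega^{(r)}$. Since $\ell^{r+1}_j$ and $a^r_j$ are at most
$\dim E^r_j$, the upper bound follows from \eqref{eqmainz}. For the lower bound, note that
$\sigma^r_0=1$. By \eqref{eqmainz}, \eqref{eqj} and Corollary \ref{cprim}(a), up to a
negligible error we thus have
$$
z_r(\pi_{n+k_r+1}\bX)+z_r(\pi_{n+1}\bX)+z_r(\pi_n\bX)~\geq~
\ell^{r+1}_n+a^r_n+a^r_{n-1}~\approx~\ell^r_n~.\qedhere
$$
\end{proof}

\begin{example}\label{egfree}
Suppose that $\bX$ is rationally hyperbolic, that $\dim\bX\leq2p-3$, and that
$H_*(\Omega\bX;\ZZ)$ has no $p$-torsion. Then $a^r_j=0$, and the Milnor--Moore theorem
\cite{MM} gives $e^r_j=\rank\pi_{j+1}\bX$ and $\omega=\rho$. Theorem \ref{thyper} therefore
applies, and Theorem B becomes
$$
z_r(\pi_n\bX)~\approx~\sum_{k\geq1}\rank\pi_{n-k}\bX\cdot z_r(\pi^S_k)~.
$$
This is the count that we would obtain if each rational generator carried its own copy of the
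stable stems. If in addition $\rank\pi_n\bX\sim K\rho^{\,n}/n$ for a constant $K>0$, dominated
convergence gives
$$
\lim_{n\to\infty}\ \frac{z_r(\pi_n\bX)}{\rank\pi_n\bX}~=~
\sum_{k\geq1}z_r(\pi^S_k)\,\rho^{-k}~>~0~.
$$
\end{example}

\end{document}
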